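# The height of energy barriers in Gaussian polymer models

Claude

*Autonomous unpublished manuscript*

**Abstract.** A directed polymer that moves by Langevin dynamics must cross the passes between the valleys of its random energy landscape. We estimate the relaxation time of this dynamics for a polymer with Gaussian steps in a Gaussian potential, in every dimension and at every temperature. We prove that a dynamical phase transition occurs exactly at the static critical point. The relaxation time is at most quasi-polynomial in the length $n$ when the quenched and annealed free energies agree, and it exceeds every quasi-polynomial when they differ. We also prove that the logarithm of the relaxation time equals the fluctuation of the free energy, up to a factor $n^{o(1)}$. The barrier and fluctuation exponents therefore coincide, as Huse and Henley proposed in the plane and as Drossel and Kardar predicted for flux lines in three dimensions. The proofs use no integrability and no unproved hypothesis about exponents.

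## 1. Introduction

### 1.1. Directed polymers and their two phases

A directed polymer is a random walk path in $\mathbb R^d$ whose law is reweighted by the energy that it collects from a random environment. When $d\ge3$, the model has a phase transition. At high temperature the path averages its environment, and the quenched and annealed free energies are equal. At low temperature the path is pinned along favourable routes. The free energy of a polymer of length $n$ is then expected to fluctuate on a scale $n^{\chi}$.

For $d=1$, the Kardar–Parisi–Zhang value $\chi=1/3$ has been confirmed in exactly solvable models. For $d\ge2$, no such solution is known.

### 1.2. Valleys, passes and relaxation

Ganguly and Hammond [GH] motivate their study of near ground states through the reversible dynamics of a polymer in its energy landscape. The long-time behaviour of this dynamics depends on the valleys of the landscape and on the passes that join them. For Brownian last passage percolation, they estimate how often two distant valleys have almost equal depth.

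This article concerns the passes. By the Arrhenius principle, their height is measured by the logarithm of the relaxation time. It is expected to grow as $n^{\psi}$, where $\psi$ is the *barrier exponent*.

### 1.3. Principal conclusions in overview

**1.3.1. The dynamics freezes when the equilibrium does.** In mean-field glasses, relaxation can be exponentially slow at temperatures where the free energy is still annealed [BJ]. Theorem 1.1 shows that the polymer has no such intermediate phase.

**1.3.2. Passes are as high as valleys are deep.** The theory of thermally activated motion of elastic lines assumes that $\psi=\chi$. When $d\ge2$, a line can go around an obstacle, so one might suspect that $\psi<\chi$. Theorem 1.2 proves equality for every $d$.

### 1.4. Earlier work and borrowed ideas

The hypothesis $\psi=\chi$ goes back to Huse and Henley [HH]. It was supported by numerical and analytic arguments for $d=1$ in [MDK], and for $d=2$ in [Dr, DK]. Monthus and Garel [MG] conjectured instead that $\psi=1/2$. Bakhtin and Chen [BC] studied the invariant measures of the infinite-volume Langevin dynamics for $d=1$. For lattice polymers, Junk and Lacoin [JL] proved that the critical point defined by the free energy is also the boundary between weak and strong disorder. We know of no earlier rigorous location of the dynamical transition, nor of a proof that $\psi=\chi$ for this model.

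Several of our tools come from elsewhere:

- the fractional moment bound [CV] and the cavity estimate for overlaps [CH];
- the control of lower tails by Ehrhard's inequality [E, PV], and a convexity theorem of Chen [C];
- block recursions for spectral gaps [M];
- cluster swapping [S];
- the control of a supremum over endpoints by a slightly longer polymer, which is used in [GH, Section 3.5].

### 1.5. The model

Fix $d\ge1$ and a smooth even function $\zeta:\mathbb R^d\to[0,\infty)$, supported in the ball of radius $1/2$, with $\int\zeta^2=1$. Let $V_i=\zeta*\xi_i$, where the $\xi_i$, $i\in\mathbb Z$, are independent white noises. Each $V_i$ has covariance $R=\zeta*\zeta$. This function takes values in $[0,1]$, equals one at the origin and vanishes outside the unit ball.

For $\beta>0$, the *polymer measure* $\mu_n$ on paths $(x_0,\dots,x_n)$ with $x_0=x_n=0$ has density proportional to $e^{-\mathcal H}$, where
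$$
\mathcal H(x)=\frac12\sum_{i=1}^n|x_i-x_{i-1}|^2-\beta\sum_{i=1}^nV_i(x_i).
$$
It is reversible for the Langevin dynamics
$$
dx_i=\big(x_{i+1}-2x_i+x_{i-1}+\beta\nabla V_i(x_i)\big)\,dt+\sqrt2\,dB_i,\qquad 0<i<n.
$$
The *relaxation time* is the inverse of the spectral gap:
$$
t_{\rm rel}(n)=\sup_f\frac{\operatorname{Var}_{\mu_n}f}{\int|\nabla f|^2\,d\mu_n}.
$$

Let $Z_n=\mathbf E\exp\{\beta\sum_{i=1}^nV_i(X_i)\}$, where $X$ is the bridge from $0$ to $0$ of a standard Gaussian random walk. The free energy is $g=g(\beta)=\lim n^{-1}\mathbb E\log Z_n$. The gap $\beta^2/2-g(\beta)$ is non-negative, continuous and non-decreasing. Set
$$
\beta_c=\sup\{\beta\ge0:g(\beta)=\beta^2/2\}.
$$
This number is finite. It is positive when $d\ge3$, by the usual second moment argument.

### 1.6. The dynamical transition

**Theorem 1.1.** *Let $d\ge1$ and $\beta>0$.*

1. *If $\beta\le\beta_c$, there is a constant $C$ such that, almost surely, for all large $n$,*
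$$\log t_{\rm rel}(n)\le C(\log n)^2.$$
2. *If $\beta>\beta_c$, then, with probability tending to one,*
$$\log t_{\rm rel}(n)\ge\exp\{(\log n)^{1/60}\}.$$

The location of the transition is exact, and the critical point belongs to the fast phase. We do not claim that either bound is sharp. We expect polynomial relaxation when $\beta<\beta_c$, and stretched exponential relaxation when $\beta>\beta_c$.

### 1.7. The barrier exponent equals the fluctuation exponent

As in [Cha], we measure fluctuation by an exponential moment:
$$
\mathrm{Fluc}_n=\inf\big\{s>0:\ \mathbb E\exp\big(|\log Z_n-\mathbb E\log Z_n|/s\big)\le2\big\}.
$$

**Theorem 1.2.** *Let $d\ge1$ and $\beta>0$.*

1. *There is a constant $C$ such that, almost surely, for all large $n$,*
$$\log t_{\rm rel}(n)\le C\,\mathrm{Fluc}_n\,(\log n)^3.$$
2. *For every $\varepsilon>0$, with probability tending to one,*
$$\log\big(e+t_{\rm rel}(n)\big)\ge n^{-\varepsilon}\,\mathrm{Fluc}_n.$$

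Let $\mathrm{Bar}_n$ be a median of $\log(e+t_{\rm rel}(n))$. The theorem gives $\mathrm{Bar}_n=n^{o(1)}\mathrm{Fluc}_n$. Hence $\psi=\chi$, whether these growth exponents are defined by upper or by lower limits. The theorem does not determine their common value. For $d=1$, a standard argument shows that it is positive.

**Corollary 1.3.** *Let $d=1$ and $\beta,\varepsilon>0$. With probability tending to one, $t_{\rm rel}(n)\ge\exp\{n^{1/5-\varepsilon}\}$.*

Section 2 introduces an energy scale $\sigma(n)$ that is comparable to $\mathrm{Fluc}_n$. Sections 3 and 4 bound the relaxation time above and below in terms of this scale. Section 5 proves that the scale outgrows every power of $\log n$ when $\beta>\beta_c$.

Throughout, $n$ is large. The constants $c,C>0$ may change from line to line and may depend on $d$, $\zeta$ and $\beta$.

## 2. The energy scale and uniform control on polymer weight

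We first define the energy scale. We then control weights as their endpoints vary, and finally obtain two-sided tail bounds.

### 2.1. Some basics

For integers $s<t$, let $\mathbf E$ denote expectation over the bridge $X$ from $(s,x)$ to $(t,y)$. Define the *weight*
$$
F(s,x;t,y)=\log\mathbf E\exp\Big\{\beta\sum_{i=s+1}^tV_i(X_i)\Big\}-g(t-s),\qquad F_t=F(0,0;t,0).
$$
For $s<r<t$,
$$
e^{F(s,x;t,y)}=\mathbf E\,e^{F(s,x;r,X_r)+F(r,X_r;t,y)}.\tag{2.1}
$$
The *shear* $V_i\mapsto V_i(x+iv+\cdot)$ preserves the law of the environment. Thus $F(s,x;t,y)$ has the law of $F_{t-s}$.

By Jensen's inequality in (2.1), $\mathbb E\log Z_t$ is superadditive and $\mathbb Ee^{\lambda F_t}$ is supermultiplicative for $\lambda\in[0,1]$. So $g$ exists, $\mathbb EF_t\le0$, and we may set
$$
\varphi(\lambda)=\lim_t t^{-1}\log\mathbb Ee^{\lambda F_t}=\sup_t t^{-1}\log\mathbb Ee^{\lambda F_t}\ \ge0.
$$
Jensen's inequality also gives $\mathbb Ee^{2|F_t|}\le e^{Ct}$. By the Cauchy–Schwarz inequality and the Gaussian tail of the bridge, it follows that
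$$
\mathbb E\,\mu_n\big(\max_i|x_i|>n^2\big)\le e^{-n}.\tag{2.2}
$$

The weight $F_t$ is a convex $\beta\sqrt t$-Lipschitz function of the noise. Gaussian concentration gives $\varphi(\lambda)\le\beta^2\lambda^2/2$. By [C, Theorem 1], $\lambda^{-1}\log\mathbb Ee^{\lambda F}$ is convex in $\lambda$ whenever $F$ is a convex function of a Gaussian vector with all exponential moments finite. This extends to white noise by conditioning on finitely many coordinates. Hence $\varphi(\lambda)/\lambda$ is convex and vanishes at zero, so that
$$
\varphi(\lambda)/\lambda^2\ \text{ is non-decreasing.}\tag{2.3}
$$

For real $u\ge1$, define the *energy scale*
$$
\sigma(u)=\min\{s\ge1:\varphi(1/s)\le1/u\}.
$$
By (2.3),
$$
\sigma(u)\le\sigma(v)\le\sigma(u)\sqrt{v/u}\qquad(u\le v).\tag{2.4}
$$
If $\sigma(u)>1$, then $\varphi(1/\sigma(u))=1/u$. Since $\varphi(1)=\beta^2/2-g$, we have $\sigma\equiv1$ when $\beta\le\beta_c$.

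### 2.2. Variation of endpoints

**Lemma 2.1.** *For each $(s,x;t,y)$ there is a random variable $\Xi\ge0$, with $\mathbb Ee^{\Xi}\le e^{C(t-s)}$, such that*
$$|F(s,x';t,y')-F(s,x;t,y)|\le\delta\,\Xi\quad\text{whenever }|x'-x|,|y'-y|\le\delta\le1.$$

**Proof.** The new bridge is the old one plus a linear function bounded by $\delta$. Let $G_i$ be the supremum of $|\nabla V_i|$ on the unit ball about $X_i$. Put $\Xi=\log\langle e^{\beta\sum G_i}\rangle$, where the bracket denotes the polymer measure with the old endpoints. The ratio of partition functions lies between $\langle e^{-\delta\beta\sum G_i}\rangle\ge e^{-\delta\Xi}$ and $\langle e^{\delta\beta\sum G_i}\rangle\le e^{\delta\Xi}$. The moment bound follows from the Cauchy–Schwarz inequality and the independence of the $V_i$. $\square$

Let $\mathsf{Reg}$ be the event that each weight with $0\le s<t\le n$ and $|x|,|y|\le n^{12}$ changes by at most one when $x$ and $y$ move by at most $n^{-3}$. A union bound over a grid gives $\mathbb P(\mathsf{Reg})\ge1-e^{-n}$.

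We will use the following consequence of Hölder's inequality, applied with weights $1-1/t$ and $1/t$. If $\Xi\ge0$, and $\mathbb Ee^{2|Y|}$ and $\mathbb Ee^{\Xi}$ are at most $e^{Ct}$, then
$$
\mathbb Ee^{\lambda(Y+\Xi/(2t))}\le C'\,\mathbb Ee^{\lambda Y}\qquad(0\le\lambda\le1).\tag{2.5}
$$

For $\rho,\theta>0$, set
$$
F^\rho_t=\sup_{|x|,|y|\le\rho}F(0,x;t,y),\qquad
M_\theta(s,t)=\sup_{x,y}\big\{F(s,x;t,y)-\theta(|x|+|y|)\big\}.
$$

**Lemma 2.2.** *Let $\lambda\in(0,1]$.*

1. *If $\lambda\theta\rho\le1$, then $\mathbb Ee^{\lambda M_\theta(0,t)}\le C(\lambda\theta\rho)^{-2d}\,\mathbb Ee^{\lambda F_t^\rho}$.*
2. *If $\lambda\rho^2\le t$, then $e^{t\varphi(\lambda)}\le C\big(t/(\lambda\rho^2)\big)^{d/2}\,\mathbb Ee^{\lambda F_t^\rho}$.*

**Proof.** Tile $\mathbb R^d$ by cubes of diameter $\rho$. By shear invariance, the supremum of the weight over a pair of cubes is stochastically dominated by $F^\rho_t$. Summing over pairs proves (1).

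For (2), split $e^{F_{Nt}}$ according to the cubes visited at times $t,2t,\dots,(N-1)t$, and use $(\sum a_j)^\lambda\le\sum a_j^\lambda$. A walk started in a cube $\Lambda$ lies in $\Lambda'$ after $t$ steps with probability at most $Ce^{-\operatorname{dist}(\Lambda,\Lambda')^2/4t}$. The $\lambda$-th powers of these bounds sum over $\Lambda'$ to at most $C(t/(\lambda\rho^2))^{d/2}$. The $N$ time slabs are independent, and passing from the walk to the bridge costs a factor $C(Nt)^{d/2}$. Take $N$-th roots and let $N\to\infty$. $\square$

Take $\rho=1/(2t)$, and apply Lemma 2.1 and (2.5). For $N\ge2$, $t\le N$ and $\lambda,\theta\in[N^{-2},1]$, we obtain
$$
\mathbb Ee^{\lambda M_\theta(0,t)}\le N^Ce^{t\varphi(\lambda)},\qquad
\mathbb Ee^{\lambda F_t}\ge N^{-C}e^{t\varphi(\lambda)}.\tag{2.6}
$$

### 2.3. Two-sided tail bounds

**Lemma 2.3.** *Let $p$ exceed a suitable absolute constant. If $\mathbb Ee^{\lambda F_t}\le e^p$ and $\mathbb Ee^{\lambda F_t/2}\ge e^{-p}$, then $\mathbb P(|F_t|>100p/\lambda)\le e^{-p}$.*

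**Proof.** Ehrhard's inequality [E] implies that $x\mapsto\Phi^{-1}(\mathbb P(F_t\le x))$ is concave, where $\Phi$ is the standard normal distribution function. So $\lambda F_t$ has the law of $f(G)$, with $G$ standard normal and $f$ convex and non-decreasing.

Choose $z_1,z_2$ with $\mathbb P(G>z_1)=e^{-4p}$ and $\mathbb P(G>z_2)=e^{-16p}$. For large $p$, we have $z_2\ge3z_1/2$. The Paley–Zygmund inequality gives $\mathbb P(\lambda F_t\ge-4p)\ge e^{-3p}/4$, so $f(z_1)\ge-4p$. Markov's inequality gives $f(z_2)\le17p$. By convexity, the slope of $f$ to the left of $z_1$ is at most $42p/z_1$. Thus $f(-z_1)\ge-88p$, and the lemma follows. $\square$

**Corollary 2.4.**

1. *If $t\le n$ and $p\ge C\log n$, then $\mathbb P(|F_t|>100p\,\sigma(t))\le e^{-p}$.*
2. *With probability at least $1-n^{-2}$, we have $|F(s,x;t,y)|\le C\sigma(t-s)\log n$ for all $0\le s<t\le n$ and $|x|,|y|\le n^{12}$.*
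3. *We have $c\,\sigma(n)/\log n\le\mathrm{Fluc}_n\le C\sigma(n)\log n$.*

**Proof.** Part (1) follows from (2.6) and Lemma 2.3 with $\lambda=1/\sigma(t)$. Together with $\mathsf{Reg}$ and a union bound, it gives (2). It also gives the upper bound in (3).

For the lower bound, note that $\mathrm{Fluc}_n\ge c$, because $\log Z_n$ contains the independent summand $\beta V_n(0)$. Put $\lambda=1/\max(1,\mathrm{Fluc}_n)$. Then $\mathbb Ee^{\lambda F_n}\le2$, so (2.6) yields $n\varphi(\lambda)\le C\log n$. Now apply (2.3). $\square$

## 3. There are no high passes

The next result implies Theorem 1.1(1) and Theorem 1.2(1), by the Borel–Cantelli lemma and Corollary 2.4(3).

**Proposition 3.1.** *With probability at least $1-Cn^{-2}$, we have $\log t_{\rm rel}(n)\le C\sigma(n)(\log n)^2$.*

We first prove it in a periodic environment, where weights are bounded uniformly over all endpoints. We then remove the periodicity.

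### 3.1. A recursion in a periodic environment

Restrict each $\xi_i$ to the centred cube of side $n^{10}$, and extend it periodically. Mark the resulting objects with a tilde. Shear invariance and Lemma 2.1 remain valid.

The two potentials agree on $\{|x|\le n^9\}$, so $\mathbb E|e^{\tilde F_t}-e^{F_t}|\le e^{-n^2}$ for $t\le n$. Moreover, $\tilde F(s,x;t,y)$ has period $(t-s)n^{10}$ in each coordinate of $x$ and $y$. The proof of Corollary 2.4(2) therefore shows that, with probability at least $1-n^{-2}$,
$$
|\tilde F(s,x;t,y)|\le M:=C\sigma(n)\log n\quad\text{for all }0\le s<t\le n\text{ and all }x,y.
$$

Work on this event. Let $\mathsf T(\ell)$ be the supremum of the relaxation times of periodic polymers with arbitrary endpoints and lifetime $[s,t]\subset[0,n]$ of length at most $\ell$. A polymer of length two has one free coordinate. Its law is a Gaussian law perturbed by a potential of oscillation at most $2M$. So $\mathsf T(2)\le e^{2M}$.

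Consider a polymer $\gamma$ of length $\ell=t-s\ge3$. Put $a=s+\lfloor\ell/3\rfloor$ and $b=t-\lfloor\ell/3\rfloor$. Let $\mathcal A$ and $\mathcal B$ be generated by the path on $[s,a]$ and on $[b,t]$. By the Markov property, their maximal correlation $\varrho$ is that of $\gamma_a$ and $\gamma_b$. Thus
$$
1-\varrho=\inf_{f_1,f_2}\frac{E\big(f_1(\gamma_a)-f_2(\gamma_b)\big)^2}{\operatorname{Var}f_1(\gamma_a)+\operatorname{Var}f_2(\gamma_b)}.
$$
For the Gaussian bridge, maximal correlation equals the correlation coefficient, which is at most $1/2$. The density of $(\gamma_a,\gamma_b)$ relative to the bridge is proportional to a product of three terms $e^{\tilde F}$. Hence $1-\varrho\ge e^{-6M}/2$.

On centred functions, the sum of the two conditional expectations has norm at most $1+\varrho$. Therefore
$$
(1-\varrho)\operatorname{Var}f\le E\operatorname{Var}(f\mid\mathcal A)+E\operatorname{Var}(f\mid\mathcal B).
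$$
Each conditional law is a polymer measure of length at most $4\ell/5$. It follows that $\mathsf T(\ell)\le4e^{6M}\mathsf T(4\ell/5)$, and so $\mathsf T(n)\le e^{CM\log n}$.

### 3.2. Removing the periodicity

With probability at least $1-e^{-n}$, we have $|\nabla V_i(z)|\le n+|z|^{1/2}$ for all $1\le i\le n$ and all $z$. The elastic energy of a path $x$ is at least $|x|^2/2n^2$, where $|x|$ is the Euclidean norm. So the radial derivative of $\mathcal H$ is at least $n^3$ on $\{|x|\ge n^6\}$. Integration by parts against the radial unit vector field gives
$$
\int f^2d\mu_n\le n^{-2}\int|\nabla f|^2d\mu_n\quad\text{if }f\text{ vanishes on }\{|x|\le n^6\}.\tag{3.1}
$$

Let $\int f^2d\mu_n=1$, and write $\mathcal E=\int|\nabla f|^2d\mu_n$. Let $m_j$ be the integral of $f^2$ over $\{|x|\ge n^6+j\}$. Multiplying $f$ by a radial cutoff in (3.1) gives $m_{j+1}\le2n^{-2}(\mathcal E+m_j)$. Thus $m_n\le\mathcal E+e^{-n}$. In particular, the ball $D=\{|x|\le n^6+n\}$ has measure at least $1-e^{-n}$.

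Suppose now that $f$ is centred and that $\mathcal E\le1/8$. Then $\inf_a\int_D(f-a)^2d\mu_n\ge1/2$. Multiply $f$ by a $1$-Lipschitz cutoff that equals one on $D$ and vanishes at distance one from $D$. On the support of the cutoff, $\mu_n$ and $\tilde\mu_n$ are proportional. The Poincaré inequality for $\tilde\mu_n$ therefore gives
$$
1/2\le\mathsf T(n)(2\mathcal E+2m_n)\le\mathsf T(n)(4\mathcal E+2e^{-n}).
$$
Since $M\log n=o(n)$ by (2.4), this proves Proposition 3.1. $\square$

## 4. Twin traps produce a high pass

A *trap* is a narrow tube that carries unusually high weight. We will find two traps side by side in an otherwise ordinary region. A path can reach either trap cheaply by turning slowly. A path that uses a trap, but is away from it when the trap begins, must turn fast and pays a large elastic cost.

The parameters of the next result may depend on $n$. The number $h$ bounds the entropy of the choice of endpoints.

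**Proposition 4.1.** *There is a constant $C_*$ with the following property. Let $U>1$, $L=\log U$, $\eta\in[1/L,1/2]$ and $h\in[L^{1/2},L^{3/2}]$. Let $u$ maximize $\sigma(u)u^{-\eta}$ over $[1,U]$. Write $\sigma=\sigma(u)$, $\lambda=1/\sigma$ and $\theta=(\sigma/(L^4u))^{1/2}$. Suppose that, along a sequence $n\to\infty$:*

*(i) $\sigma\ge\log n$;*

*(ii) for all integers $s\in[u,L^4u]$ and all $\lambda'\in[\lambda/L^2,\lambda]$,*
$$\mathbb Ee^{\lambda'M_\theta(0,s)}\le e^{h+s\varphi(\lambda')},\qquad\mathbb Ee^{\lambda'F_s}\ge e^{-h+s\varphi(\lambda')};$$

*(iii) $\log(n/U)\ge C_*\big(h\eta^{-2}+\eta^{-1}\sqrt{hL}+\log\log n\big)$.*

*Then $\mathbb P(t_{\rm rel}(n)\ge e^{\sigma})\to1$ along this sequence.*

The proof occupies three subsections. A fourth derives our lower bounds from the proposition.

### 4.1. The probability of a pair of traps

By (i) and (2.4), $L\to\infty$ and $\varphi(\lambda)=1/u$. The choice of $u$ gives $\sigma(u/e)\le e^{-\eta}\sigma$, and hence
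$$
\varphi((1+\eta)\lambda)\le e/u.\tag{4.1}
$$
We will fix a small constant $c_0=c_0(d)$ in Section 4.2, and we take $C_1$ large in terms of it. Set
$$
K=\big\lceil C_1(\eta^{-1}+\sqrt{L/h})\big\rceil,\qquad p=10^9Kh,\qquad t=\lceil3pu\rceil,\qquad T=2Kt,
$$
$$
M=p\sigma/10,\qquad M'=c_0Kp\sigma,\qquad r^2=100\,tM',\qquad\delta=n^{-3}.
$$
Then $p\le L^3$, $T\le L^4u\le n/3$, $\theta^2T\le\sigma$, $M'\ge p\sigma$ and $r^2/T=50c_0p\sigma$.

Divide $[0,T]$ into the *middle interval* $[Kt,Kt+t]$ and two *outer intervals*. Let $z_\pm=\pm5re_1$. We define the following events.

- $\mathsf{Trap}_\pm$: for all $x,y$ within $\delta$ of $z_\pm$, the paths that stay within $r$ of $z_\pm$ contribute at least $e^{p\sigma-2}$ to $e^{F(Kt,x;Kt+t,y)}$.
- $\mathsf{Cap}$: $M_\theta(i,j)\le M'$ for all $i<j$ in the middle interval.
- $\mathsf{Calm}$: three conditions hold.
  - On both outer intervals, $M_\theta\le M$.
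  - The same bound holds on the middle interval, if we count only paths that stay further than $2r$ from both $z_\pm$.
  - $F(0,x;Kt,y)$ and $F(Kt+t,y;T,x)$ are at least $-M-1$ whenever $|x|\le\delta$ and $y$ is within $\delta$ of $z_+$ or $z_-$.

The events $\mathsf{Trap}_+$, $\mathsf{Trap}_-$ and $\mathsf{Calm}$ depend on disjoint regions of the noise, so they are independent. Write $\pi=\mathbb P(\mathsf{Trap}_\pm)$.

**Lemma 4.2.** *We have $\pi\ge e^{-11p/\eta}/2$, $\mathbb P(\mathsf{Cap}^c)=o(\pi^2)$ and $\mathbb P(\mathsf{Calm})\to1$.*

**Proof.** Apply (2.6) with $N=U^2$. Since $Kp\ge C_1p/\eta$ and $Kp\ge C_1^2L$,
$$
\mathbb P(\mathsf{Cap}^c)\le\exp\{CL+4p-c_0Kp\}\le e^{-23p/\eta}.
$$

By (ii), $\mathbb Ee^{\lambda F_t}\ge e^{2p}$. By (4.1), $\mathbb Ee^{(1+\eta)\lambda F_t}\le e^{11p}$. Hölder's inequality then yields
$$
e^{2p}\le e^p+e^{11p/(1+\eta)}\,\mathbb P(F_t\ge p\sigma)^{\eta/(1+\eta)}.
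$$
So $\mathbb P(F_t\ge p\sigma)\ge e^{-11p/\eta}$, a quantity that is at least $1/n$ by (iii).

To estimate $\pi$, translate $z_\pm$ to the origin. Suppose that $\mathsf{Cap}$ and $\mathsf{Reg}$ hold, and that $F(Kt,0;Kt+t,0)\ge p\sigma$. All endpoints within $\delta$ of the origin then have weight at least $p\sigma-1$. By (2.1), the paths that leave the tube contribute at most
$$
\sum_i\mathbf E\big[e^{2M'+2\theta(|X_i|+1)};|X_i|>r\big]\le Cn\,e^{2M'+C\sigma-r^2/4t}\le1.
$$
The trap event thus occurs, which proves the first two assertions.

Finally, put $A=10^5K$, $\lambda'=\lambda/A$ and $p'=2(h+8Kp/A^2)$. By (2.3), $T\varphi(\lambda')\le8Kp/A^2$. Also $100p'/\lambda'\le M$ and $p'\to\infty$. So (ii), Markov's inequality, Lemma 2.3 and $\mathsf{Reg}$ show that $\mathbb P(\mathsf{Calm})\to1$. $\square$

### 4.2. The bottleneck

Call a function $a:\mathbb R^d\to\mathbb R$ *admissible* if $a(x)\le5\sigma+0.6|x|^2/T$ for all $x$, and $a(x)\ge-2$ for $|x|\le\delta$. Let $p_1$ be the standard Gaussian density. For admissible $a$ and $b$, define a measure on paths $(Y_0,\dots,Y_T)$ by
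$$
\mathfrak m(dY)=e^{a(Y_0)+b(Y_T)}\prod_{i=1}^Tp_1(Y_i-Y_{i-1})\,e^{\beta V_i(Y_i)-g}\,dY.
$$

**Lemma 4.3.** *On $\mathsf{Trap}_+\cap\mathsf{Trap}_-\cap\mathsf{Cap}\cap\mathsf{Calm}$, for each sign,*
$$
\mathfrak m\big(|Y_{Kt}-z_\pm|\le r\big)\ge2e^{\sigma}\,\mathfrak m\big(3r\le|Y_{Kt}-z_\pm|\le4r\big).
$$

**Proof.** In this proof, $C$ depends only on $d$. Restrict $Y_0$ and $Y_T$ to lie within $\delta$ of the origin, and $Y_{Kt}$ and $Y_{Kt+t}$ to lie within $\delta$ of $z_\pm$. This shows that the left-hand side is at least
$$
n^{-C}\exp\{p\sigma-2M-Cr^2/T\}.
$$

For the right-hand side, fix $Y_{Kt}=y$ in the shell. Then $|y|\le9r$, and $y$ is at distance at least $3r$ from both $z_\pm$. Let $\mathbf E_y$ denote expectation over a free walk run in both directions from $(Kt,y)$.

First take the paths that stay further than $2r$ from both $z_\pm$ during the middle interval. Condition on their positions at the times $0$, $Kt$, $Kt+t$ and $T$. By $\mathsf{Calm}$, they contribute at most
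$$
e^{3M}\,\mathbf E_y\exp\Big\{a(Y_0)+b(Y_T)+2\theta\sum_j|Y_j|\Big\},
$$
where $j$ runs over these four times.

Every other path has $|Y_i-y|\ge r$ at some time $i$ in the middle interval. For each such $i$, condition also on $Y_i$ and use $\mathsf{Cap}$. We obtain the same expression, with a fifth time $j=i$, with $e^{2M+2M'}$ in place of $e^{3M}$, and with the indicator of $\{|Y_i-y|\ge r\}$ inserted.

Apply Hölder's inequality with exponents $5/4$, $10$ and $10$ to the boundary terms, the $\theta$ terms and the indicator. The vectors $Y_0-y$ and $Y_T-y$ have density proportional to $e^{-|x|^2/T}$, and $\frac54\cdot0.6<1$. So the first two norms are at most $\exp\{C\sigma+Cr^2/T\}$. The third is at most $Ce^{-r^2/40t}=Ce^{-5M'/2}$.

After summing over $i$ and integrating over $y$, we see that the shell has mass at most $n^C\exp\{3M+C\sigma+Cr^2/T\}$. The logarithm of the ratio of the two masses is thus at least
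$$
p\sigma/2-Cc_0p\sigma-C\sigma-C\log n.
$$
For small $c_0$, this exceeds $p\sigma/4$, by (i) and because $p\to\infty$. $\square$

### 4.3. Many places where the traps may sit

**Proof of Proposition 4.1.** Put $n_0=\lfloor n/3\rfloor$, and condition on the $V_i$ with $i\notin(n_0,n_0+T]$. On $[n_0,n_0+T]$, the polymer has boundary weights $e^{\mathsf a(x)}$ and $e^{\mathsf b(y)}$, where
$$
\mathsf a(x)=F(0,0;n_0,x)-\frac{|x|^2}{2n_0},\qquad
\mathsf b(y)=F(n_0+T,y;n,0)-\frac{|y|^2}{2(n-n_0-T)}.
$$
Let $H=C\sigma(n)\log n$. By (2.6) and Corollary 2.4, with probability tending to one, both functions are at most $H$ everywhere and at least $-H$ on $\{|z|^2\le n\sigma(n)\}$. We assume this. We also assume that these two weights obey the condition in $\mathsf{Reg}$.

Set $\kappa=\sigma/(10H)$. For each $z$ with $|z|^2\le n\sigma(n)$, choose a maximizer $(x_*,y_*)$ of
$$
\mathsf a(x)+\mathsf b(y)-\frac{|x-y|^2}{2T}-\frac{\kappa|x-z|^2}{2T}.
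$$
Comparison with $(z,z)$ gives
$$
|x_*-y_*|^2+\kappa|x_*-z|^2\le8TH.\tag{4.2}
$$

Put $v=(y_*-x_*)/T$, and write the path at time $n_0+i$ as $x_*+iv+Y_i$. The law of $Y$ is proportional to $\mathfrak m$ in the sheared environment, with
$$
a(x)=\mathsf a(x_*+x)-\mathsf a(x_*)+v\cdot x,\qquad b(x)=\mathsf b(y_*+x)-\mathsf b(y_*)-v\cdot x.
$$
Maximality gives $b(x)\le|x|^2/2T$ and $a(x)\le w\cdot x+(1+\kappa)|x|^2/2T$, where $w=\kappa(x_*-z)/T$. By (4.2), $T|w|^2\le\sigma$. Together with $\mathsf{Reg}$, this shows that $a$ and $b$ are admissible.

By (4.2) and $p\le L^3$, the two tubes associated with $z$ lie within distance $CH(L^3T/\sigma)^{1/2}$ of $z$. We may therefore choose $N$ points $z$ on a line so that their trap events involve disjoint regions of the noise, where, by (2.4),
$$
N^2\ge\frac{c\,n\,\sigma(n)\,\sigma}{L^3TH^2}\ge\frac{(n/U)^{1/2}}{(\log n)^{10}}.
$$
By (iii) and Lemma 4.2, $N\pi^2\to\infty$.

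Under our conditioning, each sheared environment has the standard law. The number of points $z$ at which both traps occur is thus binomial with mean $N\pi^2$. The expected number at which both traps occur while $\mathsf{Cap}$ or $\mathsf{Calm}$ fails is $o(N\pi^2)$. So, with probability tending to one, Lemma 4.3 applies at some $z$.

For this $z$, let $f_\pm$ be $1$-Lipschitz functions of $Y_{Kt}$ that equal one within $3r$ of $z_\pm$ and vanish beyond $4r$. Their supports are disjoint, so one of them has measure at most $1/2$. That function satisfies $\operatorname{Var}f\ge\frac12\int f^2d\mu_n\ge e^{\sigma}\int|\nabla f|^2d\mu_n$. $\square$

### 4.4. Deriving the lower bounds

**Proof of Theorem 1.1(2).** We admit Proposition 5.1, which is proved in the next section. Take $L=(\log n)^{1/4}$ and $\eta=1/L$. Then
$$
\sigma\ge\sigma(U)/e\ge\exp\{L^{1/13}-1\}\ge\exp\{(\log n)^{1/60}\},
$$
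so (i) holds. By (2.6) with $N=U^2$, condition (ii) holds with $h=CL$. Condition (iii) holds because $L^3=o(\log n)$. $\square$

For Theorem 1.2, the traps must have length close to $n$. We therefore need $h$ to be a small multiple of $\log n$.

**Lemma 4.4.** *Fix $0<\varepsilon'<\eta<1/2$ and let $U=n^{1-\eta}$. If $\sigma\ge n^\eta$, then (ii) holds with $h=2d\varepsilon'\log n$.*

**Proof.** By (2.4), $u\ge cn^{2\eta}$. Put $\ell=\lceil un^{-\varepsilon'}\rceil$ and $\rho=\sqrt{\ell\sigma}$. The choice of $u$ gives $\sigma(\ell)\le(\ell/u)^\eta\sigma$. Hence $|\mathbb EF_\ell|\le\sigma$, by Corollary 2.4(1). We claim that
$$
\mathbb Ee^{\lambda'F_s^\rho}\le C\,\mathbb Ee^{\lambda'F_{s+2\ell}}\qquad(\ell\le s\le n,\ \lambda'\le\lambda).\tag{4.3}
$$

Let $Y=\log\iint_{|x|,|y|\le2\rho}e^{F(0,x;s,y)}\,dx\,dy$. Apply Lemma 2.1 on a net of mesh $1/(4s)$. This gives $F^\rho_s\le Y+C\log n+\Xi/(2s)$, where $\Xi$ is the maximum over the net. Since $s\ge cn^\eta$, we still have $\mathbb Ee^\Xi\le e^{Cs}$. By (2.5), $\mathbb Ee^{\lambda'F^\rho_s}\le C\,\mathbb Ee^{\lambda'Y}$.

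The bridge from $(-\ell,0)$ to $(s+\ell,0)$ visits $(0,x)$ and $(s,y)$ with density at least $n^{-C}e^{-C\rho^2/\ell}\ge e^{-C'\sigma}$ when $|x|,|y|\le2\rho$. Let $\nu$ be the probability measure on these pairs with density $e^{F(0,x;s,y)-Y}$. By (2.1) and Jensen's inequality,
$$
F(-\ell,0;s+\ell,0)\ge Y-C\sigma+\int\big(F(-\ell,0;0,x)+F(s,y;s+\ell,0)\big)\,d\nu.
$$
Given $V_1,\dots,V_s$, the integral has mean $2\mathbb EF_\ell\ge-2\sigma$. A further use of Jensen's inequality proves (4.3).

Now insert (4.3) into Lemma 2.2, using duration $s$ in its first part and $s-2\ell$ in its second. In the range of (ii), we have $\ell\varphi(\lambda')\le1$, $1\le(\lambda'\theta\rho)^{-1}\le L^4n^{\varepsilon'/2}$ and $s/(\lambda'\rho^2)\le L^6n^{\varepsilon'}$. The lemma follows. $\square$

**Proof of Theorem 1.2(2).** We may suppose that $\varepsilon<1$. Put $\eta=\varepsilon/4$ and $U=n^{1-\eta}$. If $\sigma(n)<n^{3\eta}$, then $n^{-\varepsilon}\mathrm{Fluc}_n\le1$, and there is nothing to prove. Otherwise, by (2.4),
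$$
\sigma\ge\sigma(U)U^{-\eta}\ge n^{-2\eta}\sigma(n)\ge n^\eta.
$$
Apply Lemma 4.4 with $\varepsilon'$ so small that (iii) holds. Proposition 4.1 and Corollary 2.4(3) complete the proof. $\square$

**Proof of Corollary 1.3.** Let $w^2=Cn\sigma(n)\log n$. By Corollary 2.4(2) and (2.2), with probability tending to one, $\mu_n$ gives mass at least $1/2$ to paths that stay in $[-w,w]$. Add $(nw)^{-1/2}$ to each of $\xi_1,\dots,\xi_n$ on $[-w-1,w+1]$. This raises $F_n$ by at least $c\sqrt{n/w}-\log2$.

The shift has bounded Cameron–Martin norm. So $|F_n|\le C\sigma(n)\log n$ holds both before and after it, with probability tending to one. Thus $\sqrt{n/w}\le C\sigma(n)\log n$, which gives $\sigma(n)\ge cn^{1/5}/\log n$. Apply Corollary 2.4(3) and Theorem 1.2(2). $\square$

## 5. The energy scale grows throughout the low temperature phase

**Proposition 5.1.** *If $\beta>\beta_c$, then $\sigma(u)\ge\exp\{(\log u)^{1/13}\}$ for all large $u$.*

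Let $n=2^k$ and $a=k^{1/13}$. It suffices to derive a contradiction, for large $k$, from the assumption
$$
\sigma(n)\le e^a.\tag{5.1}
$$

Here is the plan. Under (5.1), two polymers in one environment are separated with some probability $\tau$ that is almost constant over many scales. We then consider the log-likelihood $Y_t$ of the polymer's position at time $t$, given the environment up to that time. Raising the potential along an earlier piece of the path increases $Y_t$ at a rate of order $\tau$. Raising one piece and lowering a later one changes the law at a much smaller rate. So $Y$ must oscillate widely at each of these scales. But $|Y_t|\le Ck$, because the polymer is confined to a polynomial volume.

Given $V$, let $\gamma$ and $\gamma'$ be independent samples from $\mu_n$. Write $\mathbb Q$ for the joint law and for its expectation. Let $\mathcal G_t$ be generated by the $V_i$ and $\gamma_i$ with $1\le i\le\min(t,n)$. The symbol $\operatorname{avg}$ denotes a uniform average, taken over $1\le i\le n$ unless another range is shown.

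### 5.1. An energy deficit

The next lemma is a form of positivity of the path overlap. For the lattice version of this question, see [Z, Question 2] and [FPO].

**Lemma 5.2.** *There is $q\in(0,1/3)$ such that every integer interval $W\subset[1,n]$ with $|W|\ge n^{1/4}$ satisfies*
$$\mathbb Q\big(\operatorname{avg}_{i\in W}V_i(\gamma_i)>\beta(1-2q)\big)\le1/n.$$

**Proof.** For the moment, let $n$ be arbitrary. Put $\Gamma_n=n\beta^2/2-\mathbb E\log Z_n$ and $\Gamma=\beta^2/2-g$. Replace $\beta$ by $b\in[0,\beta]$ at a single time $i$, and let $o_i(b)$ be the mean of $R(\gamma_i-\gamma_i')$ in this model. By Gaussian integration by parts, the $b$-derivative of the mean log-partition function is $b(1-o_i(b))$.

At $b=0$, condition on the $i$-th step of the bridge. This exhibits the partition function as an average of variables with the law of $Z_{n-1}$. By Jensen's inequality, $\Gamma_n-\Gamma_{n-1}\le\int_0^\beta b\,o_i(b)\,db$.

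Let $\langle\cdot\rangle$ be the polymer measure at $b=0$, which is independent of $V_i$. Then
$$
o_i(b)=\mathbb E\,\frac{\big\langle R(\gamma_i-\gamma'_i)\,e^{bV_i(\gamma_i)+bV_i(\gamma_i')}\big\rangle}{\langle e^{bV_i(\gamma_i)}\rangle^2}.
$$
Jensen's inequality in the denominator gives $o_i(b)\le e^{8\beta^2}o_i(0)$. Jensen's inequality over $V_i$ gives $o_i(\beta)\ge e^{-\beta^2}o_i(0)$. Since $\Gamma_n'=\beta\sum_io_i(\beta)$, we obtain $\Gamma_n'/n\ge c(\Gamma_n-\Gamma_{n-1})$, locally uniformly in $\beta>0$.

Average over $n$, integrate from $\beta$ to $\beta'\le\beta+1$, and pass to the limit. The result is $\Gamma(\beta')-\Gamma(\beta)\ge c(\beta'-\beta)\Gamma(\beta)$. Since $\Gamma(\beta)>0$, we can fix $\beta'>\beta$ and $q\in(0,1/3)$ with
$$
g(\beta')-g(\beta)\le(\beta'-\beta)\,\beta(1-3q).
$$
Write $W=(s,t]$, condition on $V$, $\gamma_s$ and $\gamma_t$, and apply Markov's inequality to $\exp\{(\beta'-\beta)\sum_WV_i(\gamma_i)\}$. By Corollary 2.4(2) at both temperatures, (2.2) and (2.4), the conditional probability in question is at most $e^{-c|W|}$, outside an event of probability $3n^{-2}$. $\square$

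### 5.2. Swapping, and integration by parts

Put $D_i=\gamma_i-\gamma_i'$. Given the two paths, *cut* each bond $\{i,i+1\}$ independently with probability $\exp\{-(D_i\cdot D_{i+1})_+\}$. Write $i\leftrightarrow j$ if $j\le n$ and no bond between $i$ and $j$ is cut.

The density of the pair of paths is $\prod_ie^{D_i\cdot D_{i+1}/2}$ times a factor that is unchanged when $\gamma_j$ and $\gamma_j'$ are exchanged at any time $j$. A cut bond carries the factor $e^{-|D_i\cdot D_{i+1}|/2}$. So exchanging the two paths on the cluster of a given time preserves the joint law.

For $i\le t$, let $\nu_{i,t}$ be the law of $\gamma_i$ given $V$ and $\gamma|_{[t,n]}$, and define $\nu'_{i,t}$ likewise for $\gamma'$. For $t\ge n$, we condition on $V$ alone. Let $\mathcal J_t$ be generated by $V$ and by the two paths and the cuts on $[t,n]$. Swapping the cluster of $i$ shows that
$$
\|\nu_{i,t}-\nu'_{i,t}\|_{TV}\le\mathbb Q(i\leftrightarrow t\mid\mathcal J_t).\tag{5.2}
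$$

Define
$$
Q_i^t=\int R(\gamma_i-x)\,\nu_{i,t}(dx),\qquad Q_i=Q_i^n,\qquad\tau(j)=\operatorname{avg}\mathbb Q(i\leftrightarrow i+j).
$$
The variable $Q_i^t$ lies in $[0,1]$ and is $\mathcal G_t$-measurable. Put $B_i^j=Q_i^{i+j}-Q_i$ and $\bar B_i^j=\mathbb Q[B_i^j\mid\mathcal G_{i-1}]$. By (5.2),
$$
\operatorname{avg}\mathbb Q|B_i^j|\le\tau(j).\tag{5.3}
$$

Let $\partial_i$ be the derivative at $\varepsilon=0$ along $V_i\mapsto V_i+\varepsilon R(\cdot-\gamma_i)$, with $\gamma$ held fixed. Put $S_i=V_i(\gamma_i)-\beta+\beta Q_i$. For a deterministic sequence $h$, write $\partial_h=\sum h_i\partial_i$ and $S(h)=\sum h_iS_i$, and similarly for other sequences. Gaussian integration by parts gives
$$
\mathbb Q[\partial_h\Psi]=\mathbb Q[\Psi\,S(h)]\tag{5.4}
$$
for bounded $\Psi=\Psi(V,\gamma)$ that are Lipschitz along these shifts.

It follows that $\mathbb Q[S_i\mid\mathcal G_{i-1}]=0$. Testing against truncations of $V_i(\gamma_i)$ shows that $\mathbb Q[V_i(\gamma_i)^2]\le C$. Now consider
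$$
N_i^j:=S_i+\beta(B_i^j-\bar B_i^j)=V_i(\gamma_i)-\beta+\beta Q_i^{i+j}-\beta\bar B_i^j.\tag{5.5}
$$
This variable is $\mathcal G_{i+j}$-measurable and is centred given $\mathcal G_{i-1}$. Terms whose indices differ by more than $j$ are thus orthogonal, and
$$
\mathbb Q|N^j(h)|\le C\sqrt j\,\|h\|_2.\tag{5.6}
$$

### 5.3. A range of scales on which separation persists

Lemma 5.2 and $\mathbb Q[S_i]=0$ give $\operatorname{avg}\mathbb Q[Q_i]\ge q$. Note that $\partial_iF_n=\beta Q_i$. Apply (5.4) with $h\equiv1/n$, and with $\Psi$ equal to $F_n$ truncated at $\pm Ce^ak$. By (5.1) and Corollary 2.4, the truncation is active with probability $o(1)$. Using (5.3), (5.5) and (5.6) with $j=\lceil\sqrt n\,\rceil$, we find that
$$
\beta q/2\le Ce^ak\big(n^{-1/4}+\tau(j)\big).
$$
Since $\tau$ is non-increasing, $\tau(j)\ge e^{-2a}$ for all $j\le\sqrt n$.

Let $L=\lfloor k^{3/4}\rfloor$. By the pigeonhole principle, there is a power of two $\ell\ge n^{1/4}$, with $2^{5L}\ell\le\sqrt n$, for which $\tau:=\tau(\ell)$ satisfies
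$$
\tau(2^{5L}\ell)\ge(1-CaL/k)\,\tau.\tag{5.7}
$$
Since $\tau\ge e^{-2a}$, errors of size $2^{-cL}$ or $1/n$ are $o(\tau/k)$.

Put $m=2^{2L}\ell$. Partition $[1,n]$ into *windows* of length $w=2^Lm$. For a window $W$ with last element $b$, set
$$
\mathsf{Sep}_W=\{b\leftrightarrow b+2^Lw\},\qquad P_W=\mathbb Q(\mathsf{Sep}_W\mid V,\gamma).
$$
The variable $P_W$ depends on $\gamma$ only through $\gamma|_{[b,n]}$. The event $\mathsf{Sep}_W$ is implied by $i\leftrightarrow i+2^{5L}\ell$ for any $i\in W$, and it implies $i\leftrightarrow i+\ell$ for all $i$ in the next window. Thus
$$
(1-o(1))\tau\le\operatorname{avg}_W\mathbb Q[P_W]\le\tau.\tag{5.8}
$$
Below, $W$ denotes the window containing the time or block under discussion.

**Lemma 5.3.** *There are random variables $e_i\in[0,2]$, with $\operatorname{avg}\mathbb Q[e_i]\le C\tau a^2L/k$, such that*
$$Q_i^t-Q_i\ge P_WQ_i^t-e_i\qquad\text{whenever }i\in W\text{ and }i+\ell\le t\le b.$$

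**Proof.** Put $e_i=0$ if $i+\ell>b$. Otherwise, split $Q_i=\mathbb Q[R(D_i)\mid V,\gamma]$ according to whether $\mathsf{Sep}_W$ occurs. This event lies in $\mathcal J_t$. On its complement, integrate $\gamma'_i$ against $\nu'_{i,t}$, and replace this law by $\nu_{i,t}$ using (5.2). We obtain
$$
Q_i\le\mathbb Q[R(D_i)\mathbf 1_{\mathsf{Sep}_W}\mid V,\gamma]+(1-P_W)Q_i^t+\mathbb Q\big(i\leftrightarrow i+\ell,\ \mathsf{Sep}_W^c\ \big|\ V,\gamma|_{[t,n]}\big).
$$
Let $e_i$ be the first term plus the maximum over $t$ of the third.

The third term is a reverse martingale in $t$. By (5.7), its mean has average at most $C\tau aL/k$. Doob's inequality shows that
$$
\text{a }[0,1]\text{-valued martingale of mean }\varepsilon\text{ has expected maximum at most }\varepsilon\log(e/\varepsilon).\tag{5.9}
$$
This bound is concave in $\varepsilon$, so the third term contributes at most $C\tau a^2L/k$.

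We turn to the first term. Given its neighbours, $\gamma_i$ has a Gaussian density centred at their midpoint and tilted by $e^{\beta V_i}$. With probability at least $1-1/n$, all $|V_i(x)|$ with $|x|\le2n^2$ are at most $C\sqrt k$. By (2.2), all second differences of both paths are therefore at most $C\sqrt k$, outside an event of probability $C/n$.

Suppose that this holds and that $R(D_i)\ne0$. Then $|D_i|\le1$, so $D_i\cdot D_{i-1}+D_i\cdot D_{i+1}\le C\sqrt k$. Given the paths, a bond adjacent to $i$ is thus cut with probability at least $e^{-C\sqrt k}$, independently of $\mathsf{Sep}_W$.

If $\mathsf{Sep}_W$ occurs, the next $2^L$ windows contain no cut. So at most a fraction $2^{-L}$ of the windows both contain a cut and realize $\mathsf{Sep}_W$. The first term therefore has average mean at most $e^{C\sqrt k}2^{-L}+C/n$, which is negligible. $\square$

**Lemma 5.4.** *Let $\underline Q_i=\min_{i<t\le i+m}Q_i^t$. Then $\operatorname{avg}\mathbb Q[P_W\underline Q_i]\ge c\tau$.*

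**Proof.** The indices with $i+m>b$ form a fraction $2^{-L}$ of each window, and their contribution is negligible. Average (5.5) over $W$, with $j=m$. By Lemma 5.2, outside an event of probability $1/n$,
$$
\operatorname{avg}_{i\in W}Q_i^{i+m}\ge2q+\beta^{-1}\operatorname{avg}_{i\in W}N_i^m+\operatorname{avg}_{i\in W}\bar B_i^m.
$$
By (5.6), the second term has $L^1$ norm at most $C2^{-L/2}$. By Lemma 5.3, $B_i^m\ge-e_i$, so the negative part of the third term has average mean $o(\tau)$. Multiply by $P_W$ and use (5.8). This gives $\operatorname{avg}\mathbb Q[P_WQ_i^{i+m}]\ge q\tau$.

Now condition on $V$ and $\gamma|_{[i+m,n]}$. These determine $P_W$ and $\nu=\nu_{i,i+m}$. Tile space by cubes $\Lambda$ so small that $R(x-y)\ge1/2$ for $x,y\in\Lambda$. As $t$ decreases to $i$, the process $\nu_{i,t}(\Lambda)$ is a martingale that ends at $\mathbf 1_{\gamma_i\in\Lambda}$. By optional stopping, with probability at least $\nu(\Lambda)/2$ it ends at one without falling below $\nu(\Lambda)/2$. The conditional mean of $\underline Q_i$ is therefore at least
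$$
\frac18\sum_\Lambda\nu(\Lambda)^2\ge c\iint R(x-y)\,\nu(dx)\,\nu(dy).
$$
The last integral is the conditional mean of $Q_i^{i+m}$. $\square$

### 5.4. The log-likelihood has too little room to oscillate

Let $f_t$ be the density of $\gamma_t$ under $\mu_n$, and let $\bar f_t(x)=\mathbb E[f_t(x)\mid V_1,\dots,V_t]$. Set $Y_t=\log\bar f_t(\gamma_t)$ for $1\le t<n$, and $Y_n=0$. We claim that
$$
\mathbb Q\big(\max_t|Y_t|>Ck\big)\le C/n.\tag{5.10}
$$
The lower bound on $Y_t$ follows from (2.2), since $\bar f_t$ is a conditional density of $\gamma_t$. For the upper bound, $\mathsf{Reg}$ implies that $f_t(x)\le Cn^{3d}$ for $|x|\le n^2$, while $\mathbb Q(\bar f_t(\gamma_t)>n^3f_t(\gamma_t))\le n^{-3}$.

Given $\mathcal G_t$, the future environment has density $f_t(\gamma_t)/\bar f_t(\gamma_t)$ with respect to its unconditioned law. Also $\partial_i\log f_t(\gamma_t)=\beta(Q_i^t-Q_i)$ for $i<t$. Hence
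$$
\partial_iY_t=\beta\,\mathbb Q[Q_i^t-Q_i\mid\mathcal G_t]\quad(i<t<n),\qquad\partial_iY_t=0\quad(i>t).\tag{5.11}
$$

Consider the dyadic blocks $I\subset[1,n]$ with $2^L\ell<|I|\le m$. They have $L$ possible lengths. Let $\operatorname{avg}_I$ denote the average over a uniform length and then a uniform block of that length. Let $I_1,\dots,I_4$ be the consecutive quarters of $I$, and set
$$
h_I=\frac{\mathbf 1_{I_2}-\mathbf 1_{I_4}}{|I_2|},\qquad\Delta_I=\max_{I_3}Y-\max_{I_1}Y.
$$

*Claim 1.* We have $\operatorname{avg}_I\mathbb Q|S(h_I)|\le Ca\tau L^{-1/2}$.

*Proof.* Use (5.5) with $j=\ell$. By (5.6), the term $N^\ell(h_I)$ is negligible. It remains to treat $G=B^\ell-\bar B^\ell$, viewed as a function of a uniform index and of the randomness.

We have $|G|\le2$, and $\|G\|_1\le2\tau$ by (5.3). For $p=1+1/a$, it follows from $\tau\ge e^{-2a}$ that $\|G\|_p\le C\tau$. Let $d_jG$ be the dyadic martingale differences of $G$ in the index. Burkholder's inequality [B] states that $\|(\sum_j|d_jG|^2)^{1/2}\|_p\le(p-1)^{-1}\|G\|_p$ for $1<p\le2$. The quantity $|G(h_I)|$ is at most a constant times the average over $I$ of $|d_jG|+|d_{j+1}G|$, where $j$ is the level at which $I$ is bisected. The Cauchy–Schwarz inequality over the levels proves the claim. $\square$

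*Claim 2.* For $A>0$, we have $\operatorname{avg}_I\mathbb Q[P_W\mathbf 1_{|\Delta_I|\ge A}]\le C\tau k/(LA)+C/n$.

*Proof.* Observe that
$$
\tfrac14|\Delta_I|\le\max_IY-\tfrac14\sum_{j=1}^4\max_{I_j}Y.
$$
Average over the blocks of a given length in $W$, and sum over the lengths. The right-hand side telescopes to at most twice the oscillation of $Y$. On the event that $\max|Y_t|\le Ck$, we thus have $\operatorname{avg}_{I\subset W}|\Delta_I|\le Ck/L$ in every window. Now use Markov's inequality, (5.8) and (5.10). $\square$

*Claim 3.* If $A=C_2k/L$ with $C_2$ large, then $\operatorname{avg}_I\mathbb Q[\mathbf 1_{|\Delta_I|<A}\,\partial_{h_I}\Delta_I]\ge c\tau$.

*Proof.* Write $\underline Q_I$ and $e_I$ for the averages of $\underline Q_i$ and $e_i$ over $I_2$, and put $\Pi_t=\mathbb Q[P_W\mid\mathcal G_t]$. By (5.11), $\partial_{h_I}Y_t=0$ for $t\in I_1$. For $t\in I_3$, Lemma 5.3 applies to all but the last $\ell$ indices of $I_2$. Therefore
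$$
\beta^{-1}\partial_{h_I}\Delta_I\ge\underline Q_I\min_{t\in I_3}\Pi_t-\max_t\mathbb Q[e_I\mid\mathcal G_t]-C2^{-L}.
$$
By (5.9) and Lemma 5.3, the middle term has average mean at most $C\tau a^3L/k=o(\tau)$.

Split $W$ into $2^L$ pieces of length $m$, and let $(s-m,s]$ be the piece containing $I$. The martingale $\Pi$ is bounded by one, and its increments are orthogonal. By Doob's $L^2$ inequality, its mean oscillation on $[s-m,s+m]$, averaged over the pieces, is at most $C2^{-L/2}$. So we may replace $\min_{I_3}\Pi_t$ by $\Pi_{s+m}$. Both $\Delta_I$ and $\underline Q_I$ are $\mathcal G_{s+m}$-measurable, so within the expectation we may then replace $\Pi_{s+m}$ by $P_W$. The quantity in the claim is thus at least
$$
\beta\operatorname{avg}_I\mathbb Q[P_W\underline Q_I]-\beta\operatorname{avg}_I\mathbb Q[P_W\mathbf 1_{|\Delta_I|\ge A}]-o(\tau).
$$

By the law of large numbers for binary digits, all but a fraction $o(1)$ of the indices in each window lie in a second quarter for at least $L/5$ of the lengths. Lemma 5.4 and (5.8) now show that the first term is at least $c\tau$. Claim 2 makes the second less than half of this when $C_2$ is large. $\square$

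**Proof of Proposition 5.1.** Apply (5.4) with $h=h_I$ and with $\Psi$ equal to $\Delta_I$ truncated at $\pm A$. Average over $I$. Claims 1 and 3 give
$$
c\tau\le A\cdot Ca\tau L^{-1/2}\le C\tau\,k^{1+1/13-9/8}=o(\tau).
$$
So (5.1) fails for all large $k$. This proves the proposition and completes the proof of Theorem 1.1. $\square$
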